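\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\rr}{\mathbf r}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\TM}{\mathrm{TM}}

\title{Dimension-Free Estimation of Covariance Operators\\
in Banach Spaces under Heavy Tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a centered random variable with covariance operator $\Sigma$ in an
arbitrary separable Banach space $E$. Assume only that the $L_4$- and
$L_2$-norms of its linear functionals are comparable. Given $t\ge1$, we
construct from i.i.d.\ copies $X_1,\dots,X_n$ an estimator $\tilde\Sigma$ such
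that, with probability at least $1-e^{-t}$,
$$
\|\tilde\Sigma-\Sigma\|\lesssim\|\Sigma\|\sqrt{\frac{\rr_n(X)+t}{n}},
\qquad
\rr_n(X):=\frac{\bigl(\E\|X_1+\dots+X_n\|\bigr)^2}{n\|\Sigma\|}.
$$
For Gaussian $X$, the number $\rr_n(X)$ is the effective rank $\rr(\Sigma)$ of
Koltchinskii and Lounici. The result extends to moment tensors of every order,
to weaker moment assumptions and to adversarially corrupted data. If $E$ is a
Banach lattice, then the same accuracy with $\rr(\Sigma)$ in place of
$\rr_n(X)$ is attainable if and only if $E$ has finite cotype. For general
Banach spaces, finite cotype is necessary for this, but even uniform convexity
is not sufficient.
\end{abstract}

\section{Introduction}

Let $E$ be a real separable Banach space and let $U$ be the unit ball of its
dual $E^*$. Throughout, $X$ is a nonzero, centered, weakly square integrable
random variable in $E$, and $X_1,\dots,X_n$ are its i.i.d.\ copies. Write
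$$
|u|_p:=\bigl(\E|\ip Xu|^p\bigr)^{1/p},\qquad
\Sigma u:=\E\ip Xu X,\qquad u\in E^*.
$$
The norm of the covariance operator $\Sigma:E^*\to E$ is
$\|\Sigma\|=\sup_{u\in U}|u|_2^2$. One calls $X$ \emph{pregaussian} if some
centered Gaussian variable $G$ in $E$ has covariance $\Sigma$. The effective
rank of $\Sigma$ is then $\rr(\Sigma):=(\E\|G\|)^2/\|\Sigma\|$. We write
$A\lesssim B$ if $A\le CB$ for an absolute constant $C$, and use subscripts for
parameters on which $C$ may depend. The letters $\eps_j$ denote independent
random signs.

Koltchinskii and Lounici \cite{KL} proved that, for subgaussian and pregaussian
$X$, the sample covariance $\hat\Sigma$ satisfies
\begin{equation}\label{KL}
\|\hat\Sigma-\Sigma\|\lesssim\|\Sigma\|\sqrt{\frac{\rr(\Sigma)+t}{n}}
\end{equation}
with probability at least $1-e^{-t}$, whenever $t\ge1$ and $\rr(\Sigma)+t\le n$.
This asks nothing of the space, but a great deal of the distribution. Our aim
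is to keep the space arbitrary and to replace the subgaussian hypothesis by a
single moment condition.

\begin{definition}
For $p>2$ and $\kappa\ge1$, call $X$ \emph{$(p,\kappa)$-regular} if
$|u|_p\le\kappa|u|_2$ for all $u\in E^*$.
\end{definition}

Since $\|\hat\Sigma\|\ge\max_j\|X_j\|^2/n$, the sample covariance has to be
replaced by another estimator. In general, the effective rank has to be changed
as well.

\begin{definition}
The \emph{effective rank of $X$ at sample size $n$} is
$$
\rr_n(X):=\frac{\bigl(\E\|n^{-1/2}(X_1+\dots+X_n)\|\bigr)^2}{\|\Sigma\|}
\in(0,\infty].
$$
\end{definition}

In the basic case $p=4$, the results are as follows.
\begin{itemize}
\item In every separable Banach space there is an estimator $\tilde\Sigma$,
depending only on the data and on $t$, such that for every $(4,\kappa)$-regular
$X$, with probability at least $1-e^{-t}$,
\begin{equation}\label{basic}
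\|\tilde\Sigma-\Sigma\|\lesssim_\kappa\|\Sigma\|\sqrt{\frac{\rr_n(X)+t}{n}}.
\end{equation}
The leading term equals $\|\Sigma\|^{1/2}\,\E\|n^{-1}\sum_jX_j\|$. Thus, up to
scaling, the covariance can be estimated as accurately as the sample mean
estimates the mean.
\item In a Banach lattice, the rate \eqref{KL} itself is attainable for all
regular pregaussian $X$ if and only if the lattice has finite cotype. This
covers the spaces $L_s[0,1]$, $1\le s<\infty$, with no moment assumption on
$\|X\|$.
\item In a space without finite cotype, no estimator is uniformly consistent
over the regular distributions with $\rr(\Sigma)\lesssim1$.
\end{itemize}

\section{Main results}

In Euclidean and Hilbert spaces the problem is well understood. Mendelson and
Zhivotovskiy \cite{MZ} obtained the rate \eqref{KL} for $(4,\kappa)$-regular
vectors up to a logarithmic factor. Abdalla and Zhivotovskiy \cite{AZ} and
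Oliveira and Rico \cite{OR} removed this factor and allowed adversarial
corruption. Oliveira, Rico and Thompson \cite{ORT} extended the method of
\cite{OR} to tensors. The estimators of \cite{AZ,OR} truncate or trim the data
in each direction separately. Their analysis uses Gaussian perturbations of the
direction, a device tied to the Euclidean norm.

Less is known for general norms. The estimator of Lugosi and Mendelson
\cite{LM19} can be applied to $X\otimes X$, but the resulting bound contains a
Rademacher average of the same order as $\E\|\hat\Sigma-\Sigma\|$. The closest
work to ours is that of Bartl and Mendelson \cite{BM}, who introduced the idea
of estimating each link of a generic chain by a robust scalar estimator. This
gives the rate \eqref{KL} in any norm, \emph{provided that the seminorm
$|\cdot|_2$ is known in advance up to a constant factor}. In other words,
$\Sigma$ must already be known up to a constant factor in every direction. In
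the Euclidean case they replace this oracle by a crude preliminary estimate. We
follow this two-stage plan. The main new point is that, in every Banach space,
a good enough chain can be learned from the data, and its cost is at most the
error of the sample mean.

Two known theorems will be used. The first is Talagrand's majorizing measure
theorem \cite{Tal}. The second is due to Bednorz and Lata{\l}a \cite{BL}.

\begin{theorem}\label{tal}
Let $(G_v)_{v\in T}$ be a centered Gaussian process on a countable set, and let
$d(v,w)=\|G_v-G_w\|_{L_2}$. There are sets $T_s\subset T$ with
$1\le{\rm card}(T_s)\le2^{2^s}$ such that
$$
\sup_{v\in T}\sum_{s\ge0}2^{s/2}d(v,T_s)\lesssim\E\sup_{v\in T}G_v .
$$
\end{theorem}

\begin{theorem}\label{bl}
Let $V\subset\R^N$ be bounded and $b(V)=\E\sup_{v\in V}\sum_j\eps_jv_j$. Then
$V\subset V_1+V_2$ for some $V_1,V_2\subset\R^N$ with
$$
\sup_{v\in V_1}\|v\|_{\ell_1}\lesssim b(V),\qquad
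\E\sup_{v\in V_2}\sum_jg_jv_j\lesssim b(V),
$$
where the $g_j$ are independent standard normal variables.
\end{theorem}

For an integer $q\ge2$, the moment tensor of $X$ is the form
$\Sigma_q(u_1,\dots,u_q):=\E\prod_i\ip X{u_i}$. The norm of such a form is the
supremum of its absolute value over $U^q$. In particular, $\Sigma_2$ is
identified with $\Sigma$, and its norm is the operator norm. We call
$Y_1,\dots,Y_n$ an \emph{$m$-corrupted sample} if $Y_j=X_j$ for all but at most
$m$ indices. The corrupted indices and values may depend arbitrarily on
$X_1,\dots,X_n$. For $p>q$, put
$$
\alpha:=\min\Bigl\{\frac12,\,1-\frac qp\Bigr\}.
$$

\begin{theorem}\label{main}
Let $E$ be a separable Banach space, let $q\ge2$, $n\ge1$, $m\ge0$ be integers,
and let $t\ge1$. There is an estimator
$\tilde\Sigma_q=\tilde\Sigma_q(Y_1,\dots,Y_n)$ with the following property. For
all $p>q$, $\kappa\ge1$ and every $(p,\kappa)$-regular $X$, with probability at
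least $1-e^{-t}$, every $m$-corrupted sample satisfies
\begin{equation}\label{mainbd}
\|\tilde\Sigma_q-\Sigma_q\|\lesssim_{p,q,\kappa}\|\Sigma\|^{q/2}
\biggl[\Bigl(\frac{\rr_n(X)+t}{n}\Bigr)^{\alpha}
+\Bigl(\frac mn\Bigr)^{1-q/p}\biggr].
\end{equation}
\end{theorem}

The constant does not depend on $E$, and the estimator does not depend on $p$,
$\kappa$ or $\rr_n(X)$. The choice $q=2$, $p=4$, $m=0$ gives \eqref{basic}.

If $X$ is Gaussian, then $\rr_n(X)=\rr(\Sigma)$. If $X$ is subgaussian and
pregaussian, then $\rr_n(X)\lesssim\rr(\Sigma)$ by generic chaining and
Theorem~\ref{tal}, which recovers the rate \eqref{KL}. In a Hilbert space,
$\rr_n(X)\le{\rm tr}(\Sigma)/\|\Sigma\|$, which recovers the rates of
\cite{AZ,OR} apart from the dependence of the constant on $p$ and $\kappa$. For
$q=2$ and $p\ge4$, these rates are optimal already in Euclidean spaces; see
\cite{Lou,AZ}. More generally, if $E$ has type $2$ with constant $T_2(E)$, then
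symmetrization gives $\rr_n(X)\le4T_2(E)^2\E\|X\|^2/\|\Sigma\|$. This yields
the following.

\begin{corollary}
If $E$ has type $2$ and $X$ is $(4,\kappa)$-regular, then with probability at
least $1-e^{-t}$,
$$
\|\tilde\Sigma_2-\Sigma\|\lesssim_\kappa
T_2(E)\sqrt{\frac{\|\Sigma\|\,\E\|X\|^2}{n}}+\|\Sigma\|\sqrt{\frac{t+m}{n}}.
$$
\end{corollary}

We turn to the question of when $\rr_n(X)$ can be replaced by $\rr(\Sigma)$,
which depends on the covariance alone.

\begin{theorem}\label{lattice}
Let $E$ be a separable Banach lattice of finite cotype. Then Theorem~\ref{main}
holds for pregaussian $X$ with $\rr(\Sigma)$ in place of $\rr_n(X)$, for a
suitable estimator and with a constant that depends also on $E$.
\end{theorem}

Theorems~\ref{main} and~\ref{lattice} are proved together in
Section~\ref{proofs}. The rest of this section is devoted to lower bounds. The
first one shows that some assumption on $E$ is needed in Theorem~\ref{lattice},
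and also that the oracle of \cite{BM} cannot simply be removed. It is similar
in spirit to the example of Dudley, Kulkarni, Richardson and Zeitouni
\cite{DKRZ} in learning theory.

\begin{theorem}\label{lower}
Consider the following statement about a space $E$ and a number $\theta\ge0$:
for every $n\ge2$ and every estimator $\tilde\Sigma(X_1,\dots,X_n)$, there is a
$(4,2)$-regular pregaussian $X$ in $E$ such that
$$
\rr(\Sigma)\lesssim n^{4\theta}
\qquad\text{and}\qquad
\PP\bigl\{\|\tilde\Sigma-\Sigma\|\ge\|\Sigma\|/16\bigr\}\ge1/2 .
$$
\begin{enumerate}
\item[(i)] It holds with $\theta=0$ in every separable Banach space without
finite cotype.
\item[(ii)] For each $\theta\in(0,1)$, it holds in some separable uniformly
convex space.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $d=22n^3$. Independent uniform points $a,b\in S^{d-1}$ satisfy
$\PP\{|a^\top b|>n^{-1/2}\}\le2e^{-11n^2}$. By the union bound, there is a set
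$\mathcal A\subset S^{d-1}$ of cardinality $\lceil e^{4n^2}\rceil$ such that
$|a^\top b|\le n^{-1/2}$ for distinct $a,b\in\mathcal A$. For a $d\times d$
matrix $x$, let $\|x\|_F$ be the Frobenius norm, and put
$$
\|x\|_0:=\max\Bigl\{\max_{b\in\mathcal A}|b^\top xb|,\ \|x\|_F/d\Bigr\}
\le\|x\|_F .
$$
We first find a linear map $\Phi:\R^{d\times d}\to E$ and functionals
$u_b\in U$ such that
\begin{equation}\label{Phi}
\ip{\Phi x}{u_b}=b^\top xb\quad(b\in\mathcal A),\qquad
\|\Phi x\|\le2\|x\|_0^{1-\theta}\|x\|_F^{\theta}.
\end{equation}

In case (i), the Maurey--Pisier theorem \cite{MP} provides a linear map
$\iota:\ell_\infty(\mathcal A)\to E$ with
$\|y\|_\infty\le\|\iota y\|\le2\|y\|_\infty$. Take
$\Phi x=\iota\bigl((b^\top xb)_b\bigr)$ and obtain $u_b$ from the Hahn--Banach
theorem.

In case (ii), let $E_n$ be the complex interpolation space with parameter
$\theta$ between $\|\cdot\|_0$ and $\|\cdot\|_F$ on $\mathbb C^{d\times d}$.
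Its norm lies between $\|x\|_0$ and $\|x\|_0^{1-\theta}\|x\|_F^\theta$. The map
$(x,y)\mapsto(x+y,x-y)$ has norm $1$ from $\ell_1^2$ to $\ell_\infty^2$ over
the first space, and norm $\sqrt2$ on $\ell_2^2$ over the second. Interpolation
gives
$$
\|x+y\|^{2/\theta}+\|x-y\|^{2/\theta}\le2^{2/\theta}
$$
for unit vectors $x,y\in E_n$. Hence the spaces $E_n$ have a common modulus of
convexity, and their $\ell_2$-sum $E$, viewed as a real space, is uniformly
convex \cite{Day}. Let $\Phi$ be the inclusion into the summand $E_n$, and let
$u_b$ act on this summand by $x\mapsto{\rm Re}(b^\top xb)$.

For $a\in\mathcal A$, put $S_a=I+naa^\top$ and $X=\Phi(gh^\top)$, where $g,h$
are independent $N(0,S_a)$ vectors. Let $\Sigma^a$ be the covariance of $X$.
Each linear functional of $X$ is a bilinear form in two independent standard
Gaussian vectors. Therefore $|u|_4^4\le9|u|_2^4$, and $X$ is $(4,2)$-regular.
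By \eqref{Phi}, $\|\Sigma^a\|\le4(1+n)^2$, and
$$
\ip{\Sigma^au_a}{u_a}=(1+n)^2,\qquad \ip{\Sigma^au_b}{u_b}\le4\quad(b\ne a).
$$
It follows that $\|\Sigma^a\|\ge(1+n)^2$, and that
$\|\Sigma^a-\Sigma^b\|\ge(1+n)^2/2$ for $a\ne b$.

The Gaussian variable with covariance $\Sigma^a$ is $\Phi(W)$, where
$W=S_a^{1/2}W_0S_a^{1/2}$ and $W_0$ has i.i.d.\ standard normal entries. We have
$\E\|W\|_F\le d+n\lesssim n^3$ and
$$
\E\|W\|_0\le(1+n)+2\sqrt{2\log(2\,{\rm card}(\mathcal A))}+2\lesssim n .
$$
By H\"older's inequality, $\E\|\Phi(W)\|\lesssim n^{1+2\theta}$. Thus
$\rr(\Sigma^a)\lesssim n^{4\theta}$.

Finally, let $a$ be uniform on $\mathcal A$. The Kullback--Leibler divergence
of $N(0,S_a)$ from $N(0,I)$ is at most $n/2$, and the sample is a function of
$2n$ such vectors. So the mutual information between $a$ and the sample is at
most $n^2$. By Fano's inequality, every guess of $a$ is wrong with probability
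at least $1-(n^2+\log2)/(4n^2)>1/2$. An estimate of $\Sigma^a$ with error less
than $(1+n)^2/4$ identifies $a$. Since $(1+n)^2/4\ge\|\Sigma^a\|/16$, the
result follows.
\end{proof}

\begin{corollary}
A separable Banach lattice $E$ has finite cotype if and only if there are a
constant $C$ and estimators $\tilde\Sigma(X_1,\dots,X_n)$, $n\ge1$, such that
$$
\PP\Bigl\{\|\tilde\Sigma-\Sigma\|\le C\|\Sigma\|\sqrt{\rr(\Sigma)/n}\Bigr\}\ge2/3
$$
for all $n$ and all $(4,2)$-regular pregaussian $X$ in $E$.
\end{corollary}

\begin{proof}
For one direction, use Theorem~\ref{lattice} with $t=2$ and $m=0$, noting that
$\rr(\Sigma)\ge2/\pi$. For the other, use Theorem~\ref{lower}(i) with large $n$.
\end{proof}

The second lower bound explains why the Hilbert space estimators do not suffice
for Theorem~\ref{main}. No scalar estimator of variance, applied in each
direction separately, has accuracy \eqref{basic} in general. This includes
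truncated means, trimmed means and medians of means.

\begin{theorem}\label{direction}
Let $1\le r\le n$ and let $\Psi:\R^n\to\R$ be measurable. There is a
$(4,2)$-regular $X$ in $c_0$ with $1\le\|\Sigma\|\le2$ and $\rr_n(X)\lesssim r$
such that, with probability at least $2/5$,
$$
\sup_{u\in U}\bigl|\Psi(\ip{X_1}u,\dots,\ip{X_n}u)-\ip{\Sigma u}u\bigr|
\ge\frac13\Bigl(\frac rn\Bigr)^{1/3}.
$$
\end{theorem}

\begin{proof}
Put $\lambda=(n/r)^{1/6}$ and $k=\lceil10n/\lambda^4\rceil\le11n/\lambda^4$,
and let $\eta>0$ be small. Take independent symmetric random variables as
follows: signs $\eps,\eps'$; a variable $\zeta\in\{0,\pm\lambda\}$ with
$\PP\{\zeta\ne0\}=\lambda^{-4}$; and variables
$\xi^1,\dots,\xi^d\in\{0,\pm\eta,\pm\lambda\}$ with
$$
\PP\{|\xi^i|=\eta\}=\frac12,\qquad
\PP\{|\xi^i|=\lambda\}=\frac{\eta^4}{\lambda^4},\qquad
d=\Bigl\lceil3\cdot4^n\Bigl(\frac{2\lambda^4}{\eta^4}\Bigr)^k\Bigr\rceil .
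$$
Let $X=(\eps'+\zeta,\ \eps+\xi^1,\dots,\eps+\xi^d,0,0,\dots)$. The variables
$\eps'+\zeta$, $\eps$ and $\xi^i$ have kurtosis at most $8$, and hence so do
their linear combinations. The first coordinate of $X$ has variance
$1+\lambda^{-2}$, and the others have variance at most $1+\eta^2$.

The probability that some sequence $(\xi^i_j)_{j\le n}$ has more than $k$
entries of modulus $\lambda$ is at most $d\,2^n(\eta/\lambda)^{4(k+1)}$. This
tends to $0$ with $\eta$. Therefore, for small $\eta$,
$$
\E\Bigl\|n^{-1}\sum_jX_j\Bigr\|\lesssim n^{-1/2}+\lambda k/n\lesssim\sqrt{r/n},
$$
so that $\rr_n(X)\lesssim r$.

With probability at least $0.9$, the sequence $(\zeta_j)_{j\le n}$ has at most
$k$ nonzero entries. Given such a sequence, each $(\xi^i_j)_{j\le n}$ equals it
with probability at least $4^{-n}(\eta^4/(2\lambda^4))^k\ge3/d$. So the event
$B$ that $(\xi^i_j)_j=(\zeta_j)_j$ for some $i$ has probability at least $0.85$.

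Let $A$ be the event that the error of $\Psi$ is less than $\lambda^{-2}/3$ at
every coordinate functional. If $\eta^2\le\lambda^{-2}/3$, then
$$
\Psi\bigl((\eps_j'+\zeta_j)_j\bigr)>1+\tfrac23\lambda^{-2}\ \text{ on }A,
\qquad
\Psi\bigl((\eps_j+\zeta_j)_j\bigr)<1+\tfrac23\lambda^{-2}\ \text{ on }A\cap B .
$$
The two arguments of $\Psi$ have the same law. Hence
$\PP(A)+\PP(A\cap B)\le1$, which gives $\PP(A)\le0.575$.
\end{proof}

\section{Proof of the upper bounds}\label{proofs}

In this section, the constants in $\lesssim$ may depend on $p,q,\kappa$, and in
the lattice case also on $E$. All the bounds are homogeneous, so we carry out
the analysis with $\|\Sigma\|=1$. The construction does not use this
normalization.

Fix a countable weak$^*$ dense set $U_0\subset U$. By H\"older's inequality,
regularity implies
\begin{equation}\label{L1}
|u|_2\le|u|_p\le K|u|_1,\qquad K:=\kappa^{2(p-1)/(p-2)}.
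\end{equation}
Put $b=p/q>1$, $f_u(x)=\ip xu^q$ and $\mu(u)=\E f_u(X)$. Another application of
H\"older's inequality gives
\begin{equation}\label{incr}
\|f_u(X)\|_{L_b}\le\kappa^q,\qquad
\|f_u(X)-f_v(X)\|_{L_b}\lesssim|u-v|_1,\qquad u,v\in U .
\end{equation}

It is enough to find a bounded function $\psi$ on $U_0$, computed from the
data, such that $\sup_{U_0}|\psi-\mu|$ satisfies the required bound. To see
this, let $\mathcal S$ be the closed linear span of the forms $x^{\otimes q}$,
$x\in E$. It is separable, and its elements are weak$^*$ continuous on $U^q$.
It contains $\Sigma_q$, because the Bochner integral
$\E X^{\otimes q}1_{\{\|X\|\le L\}}$ is within
$\kappa^q\PP\{\|X\|>L\}^{1-q/p}$ of $\Sigma_q$. Choose
$\tilde\Sigma_q\in\mathcal S$ that minimizes
$\sup_{u\in U_0}|\tilde\Sigma_q(u,\dots,u)-\psi(u)|$ up to a factor $2$. By the
triangle inequality and polarization,
$$
\|\tilde\Sigma_q-\Sigma_q\|\le3\,\frac{q^q}{q!}\,\sup_{U_0}|\psi-\mu| .
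$$

Let $N=\lfloor n/3\rfloor$, and let $k=2^{s_0}$ be the least power of two with
$k\ge t+3m+4$. If $k>N/100$, then $t+m\gtrsim n$, and $\psi=0$ suffices. So we
assume $k\le N/100$ and set $S=\lfloor\log_2N\rfloor$. The first $2N$
observations will be used to choose a chain, and the next $N$ to estimate its
links.

A \emph{chain} is a sequence $\mathcal T=(T_0,\dots,T_S)$ of subsets of $U_0$
with $1\le{\rm card}(T_s)\le2^{2^s}$. There are countably many chains. For a
function $D\ge0$ on $U_0-U_0$, define
$$
\Gamma(\mathcal T,D):=\sup_{u\in U_0}\sum_{s=0}^S\sqrt{\frac{2^s}N}\,
\min_{v\in T_s}D(u-v),\qquad
\Gamma_*:=\inf_{\mathcal T}\Gamma(\mathcal T,|\cdot|_1).
$$
The weights $\sqrt{2^s/N}$ add up to less than $4$. So an additive error
$\delta$ in $D$ changes $\Gamma$ by at most $4\delta$. This is why the metric
need not be known at small scales. Note also that $\Gamma_*\le8$.

We first show that a good chain exists.

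\begin{lemma}\label{chain}
We have $\Gamma_*\lesssim R:=\E\|N^{-1}\sum_{j\le N}\eps_jX_j\|$, and
$R\lesssim\sqrt{\rr_n(X)/n}$. If $X$ is pregaussian, then also
$\Gamma_*\lesssim\sqrt{\rr(\Sigma)/n}$.
\end{lemma}

\begin{proof}
The last claim follows from Theorem~\ref{tal}, since $|\cdot|_1\le|\cdot|_2$.
Symmetrization and Jensen's inequality give
$NR\le2\E\|\sum_{j\le n}X_j\|$, which is the second claim. For the first, we may
assume that $R<\infty$. By the symmetrization and contraction inequalities
\cite{LT},
$$
\E\sup_{w\in U_0-U_0}\Bigl|N^{-1}\sum_{j\le N}|\ip{X_j}w|-|w|_1\Bigr|\le8R .
$$
By Markov's inequality, there are $x_1,\dots,x_N\in E$ such that the vectors
$x(u)=(\ip{x_j}u)_{j\le N}$ satisfy
$$
|u-v|_1\le N^{-1}\|x(u)-x(v)\|_{\ell_1}+24R\quad(u,v\in U_0),\qquad
b(x(U_0))\le3NR .
$$
Apply Theorem~\ref{bl} to $x(U_0)$, and then Theorem~\ref{tal} to the Gaussian
part. We obtain decompositions $x(u)=y(u)+z(u)$ and sets $A_s\subset\R^N$ with
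$1\le{\rm card}(A_s)\le2^{2^s}$ such that, for all $u\in U_0$,
$$
\|y(u)\|_{\ell_1}\lesssim NR,\qquad
\sum_{s\ge0}2^{s/2}\min_{a\in A_s}\|z(u)-a\|_{\ell_2}\lesssim NR .
$$
For $a\in A_s$, choose $u_a\in U_0$ with
$\|x(u_a)-a\|_{\ell_1}\le\inf_{u\in U_0}\|x(u)-a\|_{\ell_1}+NR$. Then, for every
$u\in U_0$,
$$
|u-u_a|_1\le2N^{-1}\|x(u)-a\|_{\ell_1}+25R
\lesssim R+N^{-1/2}\|z(u)-a\|_{\ell_2}.
$$
Hence the chain $T_s=\{u_a:a\in A_s\}$ satisfies
$\Gamma(\mathcal T,|\cdot|_1)\lesssim R$.
\end{proof}

To find such a chain from the data, we need a rough estimate of $|\cdot|_1$. A
\emph{pilot} is a bounded function $D\ge0$ on $U_0-U_0$ computed from $N$
observations. We say that it is \emph{$\delta$-accurate} if
\begin{equation}\label{acc}
\bigl|D(w)-|w|_1\bigr|\le\tfrac12|w|_1+\delta\qquad\text{for all }w\in U_0-U_0 .
\end{equation}
The next lemma uses the small-ball and median-of-means arguments of
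\cite{Men,LM19}. For Theorem~\ref{main} it is applied with $\phi(x)=x$.

\begin{lemma}\label{pilot}
Let $\phi:E\to E$ be a Borel map, $Z=\phi(X)$ and $Z_j=\phi(X_j)$. Put
$$
\beta:=\sup_{u\in U}\E|\ip{X-Z}u|,\qquad
R_\phi:=\E\Bigl\|N^{-1}\sum_{j\le N}\eps_jZ_j\Bigr\| .
$$
Take $8k$ disjoint blocks of size $\ell=\lfloor N/(8k)\rfloor$ in
$\{1,\dots,N\}$, and let $D(w)$ be the median of the block averages of
$|\ip{Z_j}w|$. If $\ell\ge(32K)^2$, then with probability at least $1-e^{-k}$
the pilot $D$ is $\delta$-accurate with $\delta=512(R_\phi+\beta)$.
\end{lemma}

\begin{proof}
We may assume that $\delta<\infty$, and $\delta>0$ since $X\ne0$. For nonzero
$w\in U_0-U_0$, put $\lambda(w)=\max\{\|w\|,|w|_1/\delta\}$. Let $V$ be the
countable set of all the vectors $w/\lambda(w)$. Each $u\in V$ satisfies
$\|u\|\le1$ and, by \eqref{L1}, $|u|_2\le K\delta$.

Let $W_i(u)$ be the $i$th block average of $|\ip{Z_j}u|-\E|\ip Zu|$. Replacing
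$Z$ by $X$ changes $W_i(u)$ by at most $2\beta$ in $L_1$. Hence
$\E|W_i(u)|\le K\delta/\sqrt\ell+2\beta$. Symmetrization and contraction,
together with $8k\ell\ge N/2$, give
$$
\E\sup_{u\in V}\Bigl|\frac1{8k}\sum_i\eps_iW_i(u)\Bigr|
\le\frac{4}{8k\ell}\,\E\Bigl\|\sum_{j\le N}\eps_jZ_j\Bigr\|\le8R_\phi .
$$
Let $h(x)=\min\{4|x|/\delta,1\}$ and $F=\sup_{u\in V}(8k)^{-1}\sum_ih(W_i(u))$.
Applying symmetrization and contraction once more, now over the blocks, we get
$$
\E F\le\frac4\delta\Bigl(\frac{K\delta}{\sqrt\ell}+2\beta+16R_\phi\Bigr)\le\frac14 .
$$
Changing one block changes $F$ by at most $1/(8k)$. By the bounded differences
inequality, $F<1/2$ with probability at least $1-e^{-k}$. On this event, for
each $u\in V$, more than half of the blocks have $|W_i(u)|<\delta/4$. Hence
$|D(u)-|u|_1|\le\delta/4+\beta\le\delta/2$. By homogeneity,
$|D(w)-|w|_1|\le\lambda(w)\delta/2$. Since $\|w\|\le2$, this implies \eqref{acc}.
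\end{proof}

In a lattice, a better map $\phi$ can be learned from the data. We recall the
facts needed for this from \cite[1.b.14, 1.d.5, 1.f.9]{LiT}. A separable Banach
lattice $E$ of finite cotype is $q_0$-concave for some integer $q_0\ge2$. It is
order continuous and can be represented as a K\"othe function space with
$L_\infty(\nu)\subset E\subset L_1(\nu)$, where $\nu$ is a probability measure
and $L_1(\nu)$ is separable. Its bounded functionals are given by integration
against functions. Concavity provides a constant $M$ such that, for every
$\gamma\ge q_0$, every $h\in E$ and every random element $F$ of $E$,
\begin{equation}\label{concave}
\bigl(\E|F(z)|^\gamma\bigr)^{1/\gamma}\le h(z)\ \ \nu\text{-a.e.}
\quad\Longrightarrow\quad
\bigl(\E\|F\|^\gamma\bigr)^{1/\gamma}\le M\|h\| .
\end{equation}
In the lattice case we take $\psi=0$ whenever $q_0k>N/100$, so we may assume
$q_0k\le N/100$.

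\begin{lemma}\label{latpilot}
Let $E$ be a separable Banach lattice of finite cotype. There is a pilot,
depending only on $E$, $N$ and $k$, with the following property. If $X$ is
$(p,\kappa)$-regular and pregaussian, and $k\le c(K,E)N$, then with probability
at least $1-2e^{-k}$ the pilot is $\delta$-accurate with a nonrandom
$\delta\lesssim\sqrt{\rr(\Sigma)/n}$.
\end{lemma}

\begin{proof}
Take jointly measurable versions of $X(z)$ and $G(z)$, and put
$\sigma(z)=(\E G(z)^2)^{1/2}$. Then $\sigma=\sqrt{\pi/2}\,\E|G|$ belongs to
$E$, and $\|\sigma\|\lesssim\E\|G\|=\sqrt{\rr(\Sigma)}$. We claim that, for
almost every $z$,
\begin{equation}\label{pointwise}
\E X(z)^2=\sigma(z)^2,\qquad \sigma(z)\le K\,\E|X(z)| .
\end{equation}
Take increasing finite partitions that generate the $\sigma$-field up to null
sets. Let $u_{i,z}\in E^*$ be the average over the cell of the $i$th partition
that contains $z$. By martingale convergence and Fubini's theorem, for almost
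every $z$ we have $\ip X{u_{i,z}}\to X(z)$ and $\ip G{u_{i,z}}\to G(z)$ almost
surely. The second sequence is Gaussian, so $|u_{i,z}|_2\to\sigma(z)$. The
first sequence is therefore bounded in $L_p$ and converges in $L_2$. Now
\eqref{pointwise} follows from \eqref{L1}.

Let $N_1=\lfloor N/2\rfloor$ and $\gamma=q_0k$. From the first $N_1$
observations, form $4\gamma$ disjoint blocks of size
$\ell=\lfloor N_1/(4\gamma)\rfloor$. Let $Q_i\in E$ be the block averages of
$|X_j|$. Define $\hat\sigma\in E$ by letting $\hat\sigma(z)$ be the $2\gamma$-th
largest of the numbers $Q_i(z)$.

By Markov's inequality in each block,
$\PP\{\hat\sigma(z)>\lambda\sigma(z)\}\le(4/\lambda)^{2\gamma}$ for $\lambda>0$.
Integration gives $(\E\hat\sigma(z)^\gamma)^{1/\gamma}\le8\sigma(z)$. By
\eqref{concave}, with probability at least $1-e^{-2k}$,
\begin{equation}\label{up}
\|\hat\sigma\|\le8e^2M\|\sigma\| .
\end{equation}

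Next, the inequality $e^{-x}\le1-x+x^2/2$ for $x\ge0$, Chernoff's bound and
\eqref{pointwise} give
$\PP\{Q_i(z)<\sigma(z)/(2K)\}\le e^{-\ell/(8K^2)}$. Consider the random set
$B=\{z:\hat\sigma(z)<\sigma(z)/(2K)\}$. If $c(K,E)$ is small enough, then
$\ell\ge32K^2$, and
$$
\PP\{z\in B\}\le\bigl(4e^{-\ell/(8K^2)}\bigr)^{2\gamma}\le e^{-c_1N}
$$
with $c_1=c_1(K)>0$. Apply \eqref{concave} with exponent $q_0$, and then
Markov's inequality. With probability at least $1-e^{-c_1N/2}\ge1-e^{-2k}$,
\begin{equation}\label{down}
\|\sigma1_B\|\le M\|\sigma\|e^{-c_1N/(2q_0)}\lesssim\|\sigma\|/\sqrt N .
\end{equation}

Condition on the first $N_1$ observations, and suppose that \eqref{up} and
\eqref{down} hold. Put $H=\sqrt N\hat\sigma$, $\phi(x)=(x\wedge H)\vee(-H)$ and
$Z=\phi(X)$. Pointwise,
$$
\E|X-Z|\le\min\{\sigma,\sigma^2/H\}\le\sigma1_B+2K\sigma/\sqrt N .
$$
Since $|\ip{X-Z}u|\le\ip{|X-Z|}{|u|}$, it follows that
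$\beta\lesssim\|\sigma\|/\sqrt N$. Moreover, $|Z|\le H$ and $\E Z^2\le\sigma^2$
pointwise. For independent copies $Z_j$ of $Z$, Bernstein's inequality gives
$$
\Bigl(\E\Bigl|\sum_{j\le N_1}\eps_jZ_j(z)\Bigr|^{q_0}\Bigr)^{1/q_0}
\lesssim\sqrt N\,\bigl(\sigma(z)+\hat\sigma(z)\bigr).
$$
By \eqref{concave} and \eqref{up},
$\E\|N_1^{-1}\sum_{j\le N_1}\eps_jZ_j\|\lesssim\|\sigma\|/\sqrt N$. It remains
to apply Lemma~\ref{pilot}, with this $\phi$ and with $N_1$ in place of $N$, to
the next $N_1$ observations. The total failure probability is at most
$2e^{-2k}+e^{-k}\le2e^{-k}$.
\end{proof}

The links will be estimated by trimmed means. As in \cite{LM21,OR}, we compare
these with truncated means. For $y\in\R^N$ and an integer $1\le l\le N$, let
$\TM_l(y)$ be $N^{-1}$ times the sum of the coordinates that remain after
deleting the $\min\{11l,N\}$ coordinates of largest modulus. Let $[x]_L$ denote
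the point of $[-L,L]$ nearest to $x$.

\begin{lemma}\label{trim}
Let $\xi,\xi_1,\dots,\xi_N$ be i.i.d.\ with $\|\xi\|_{L_b}\le A$, and put
$L=A(N/l)^{1/b}$. The following bounds hold simultaneously for all $y\in\R^N$
that differ from $(\xi_j)$ in at most $l$ coordinates.
\begin{enumerate}
\item[(i)] With probability at least $1-e^{-13l}$,
$$
|\TM_l(y)-\E\xi|\le\Bigl|N^{-1}\sum_j[\xi_j]_L-\E[\xi]_L\Bigr|
+14A(l/N)^{1-q/p}.
$$
\item[(ii)] With probability at least $1-e^{-4l}$,
$\ |\TM_l(y)-\E\xi|\lesssim A(l/N)^\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number of indices with $|\xi_j|>L$ is binomial with mean at most $l$. It
exceeds $10l$ with probability at most $(e/10)^{10l}\le e^{-13l}$. If it does
not, then all the retained coordinates of $y$ lie in $[-L,L]$. In that case
$\TM_l(y)$ differs from $N^{-1}\sum_j[y_j]_L$ by at most $11Ll/N$, and from
$N^{-1}\sum_j[\xi_j]_L$ by at most $13Ll/N$. Also,
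$$
|\E\xi-\E[\xi]_L|\le A^bL^{1-b}=Ll/N=A(l/N)^{1-q/p}.
$$
This proves (i).

By Bernstein's inequality, with probability at least $1-2e^{-6l}$, the first
term in (i) is $\lesssim\|[\xi]_L\|_{L_2}\sqrt{l/N}+Ll/N$. Here
$\|[\xi]_L\|_{L_2}\le A$ if $b\ge2$, and
$\|[\xi]_L\|_{L_2}\le A^{b/2}L^{1-b/2}=L\sqrt{l/N}$ if $b<2$. This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{lattice}]
For Theorem~\ref{main}, use the pilot of Lemma~\ref{pilot} with $\phi(x)=x$,
and put $r=\rr_n(X)$. For Theorem~\ref{lattice}, use the pilot of
Lemma~\ref{latpilot}, and put $r=\rr(\Sigma)$. Write
$$
\Delta:=\sqrt{\frac{r+t}n},\qquad
\mathcal R:=\Delta^{2\alpha}+\Bigl(\frac kN\Bigr)^{1-q/p}.
$$
Since $k\lesssim t+m$ and $t\le n$, it suffices to construct $\psi$ such that
$\sup_{U_0}|\psi-\mu|\lesssim\mathcal R$ with probability at least $1-e^{-t}$.
By Lemma~\ref{chain}, $\Gamma_*\lesssim\Delta$.

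\medskip\noindent\emph{Candidate estimators.}
Let $J$ be an $N$-element subset of $\{1,\dots,2N\}$, and let $D$ be the pilot
computed from $(Y_j)_{j\in J}$. Let $\mathcal T$ be the first chain, in a fixed
enumeration, for which
$$
\Gamma(\mathcal T,D)\le\inf_{\mathcal T'}\Gamma(\mathcal T',D)+N^{-1}\sup D .
$$
Let $\pi_su$ be a minimizer of $D(u-v)$ over $v\in T_s$. For a function $f$,
write $\TM_l(f)$ for the trimmed mean of $(f(Y_j))_{2N<j\le3N}$. Define
$$
\psi_J(u):=\TM_k(f_{\pi_{s_0}u})
+\sum_{s=s_0+1}^S\TM_{2^s}\bigl(f_{\pi_su}-f_{\pi_{s-1}u}\bigr),\qquad u\in U_0 .
$$
This function takes finitely many values.

In the next three steps, $J$ is fixed and $D$, $\mathcal T$, $\pi_s$ are
computed from the uncorrupted variables $(X_j)_{j\in J}$. They are then
independent of $(X_j)_{2N<j\le3N}$. All the events below are defined in terms
of $X_1,\dots,X_n$ alone. Since $m\le k$, the resulting bounds hold for every
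corruption of the observations with indices $2N<j\le3N$.

\medskip\noindent\emph{The selected chain.}
Put $d_s(u)=|u-\pi_su|_1\le2$. We claim that, with probability at least
$1-2e^{-k}$,
\begin{equation}\label{sum}
\sup_{u\in U_0}\sum_{s=0}^S(2^s/N)^\alpha d_s(u)\lesssim\mathcal R .
\end{equation}
The left side is always $\lesssim1$. So we may assume that $k/N$ is small
enough for Lemma~\ref{pilot} or Lemma~\ref{latpilot} to apply, since otherwise
$\mathcal R\gtrsim1$. Then, with the stated probability, \eqref{acc} holds with
$\delta\lesssim\Delta$. It gives $|w|_1\le2D(w)+2\delta$ and
$D(w)\le\frac32|w|_1+\delta$. Consequently,
$$
\sum_{s=0}^S\sqrt{\frac{2^s}N}\,d_s(u)\le2\Gamma(\mathcal T,D)+8\delta
\le3\Gamma_*+16\delta+\frac{2(3+\delta)}N\lesssim\Delta .
$$
This is \eqref{sum} if $\alpha=1/2$. If $\alpha<1/2$, we use its consequence
$d_s(u)\lesssim\min\{1,\Delta(2^s/N)^{-1/2}\}$ and split the sum at
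$2^s/N=\Delta^2$. Both parts are bounded by geometric series with sum
$\lesssim\Delta^{2\alpha}$. This proves \eqref{sum}.

\medskip\noindent\emph{The links.}
Condition on $(X_j)_{j\in J}$. For $s_0<s\le S$, there are at most
$e^{2\cdot2^s}$ pairs $(v,v')\in T_s\times T_{s-1}$. Apply
Lemma~\ref{trim}(ii), with $l=2^s$, to each function $f_v-f_{v'}$, and use
\eqref{incr}. Outside an event of probability at most
$\sum_{s>s_0}e^{-2\cdot2^s}\le2e^{-4k}$, for all $u$ and $s$, the $s$th summand
of $\psi_J(u)$ differs from $\mu(\pi_su)-\mu(\pi_{s-1}u)$ by
$$
\lesssim(2^s/N)^\alpha\bigl(d_s(u)+d_{s-1}(u)\bigr).
$$
In addition, $|\mu(u)-\mu(\pi_Su)|\lesssim d_S(u)$ and $2^S/N>1/2$. Summing and
using \eqref{sum}, we obtain
\begin{equation}\label{links}
\sup_{U_0}|\psi_J-\mu|\lesssim\mathcal R+\max_{v\in T_{s_0}}|\TM_k(f_v)-\mu(v)| .
\end{equation}

\medskip\noindent\emph{The initial term.}
Suppose first that $p\le2q$. By Lemma~\ref{trim}(ii) and the union bound, the
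maximum in \eqref{links} is $\lesssim(k/N)^{1-q/p}\le\mathcal R$ with
probability at least $1-e^{-3k}$. In this case let $\Omega_*$ be the whole
probability space.

If $p>2q$, the same argument would give only $\sqrt{k/N}$, so we compare with a
nonrandom chain. Fix $\mathcal T^*$ with
$\Gamma(\mathcal T^*,|\cdot|_1)\lesssim\Delta$, and let $\pi_s^*$ be its
nearest point maps for $|\cdot|_1$. Put $L=\kappa^q(N/k)^{1/b}$ and
$$
V(u):=N^{-1}\sum_{2N<j\le3N}[f_u(X_j)]_L-\E[f_u(X)]_L .
$$
By \eqref{incr} and Bernstein's inequality, for fixed $u,v\in U_0$ and $l\ge1$,
each of the bounds
\begin{equation}\label{bern}
|V(u)|\lesssim\sqrt{\frac lN}+\frac{Ll}N,\qquad
|V(u)-V(v)|\lesssim|u-v|_1\sqrt{\frac lN}+\frac{Ll}N
\end{equation}
holds with probability at least $1-2e^{-6l}$. Let $s_1\le s_0$ be the least
integer with $2^{s_1}\ge t$. Use the first bound on $T_{s_1}^*$ with
$l=2^{s_1}$. Use the second on $T^*_s\times T^*_{s-1}$ with $l=2^s$, for
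$s_1<s\le s_0$. This gives an event $\Omega_*$, which does not depend on $J$,
with
$$
\PP(\Omega_*^c)\le\sum_{s\ge s_1}2e^{-4\cdot2^s}\le e^{-t}/2,
$$
on which
$$
\sup_{u\in U_0}|V(\pi^*_{s_0}u)|\lesssim\sqrt{t/N}+\Delta+Lk/N\lesssim\mathcal R .
$$
Now, for each of the at most $2^k$ points $v\in T_{s_0}$, apply the second
bound in \eqref{bern} to the pair $(v,\pi_{s_0}^*v)$ with $l=k$, and apply
Lemma~\ref{trim}(i) to $f_v$ with $A=\kappa^q$ and $l=k$. All these bounds hold
outside an event of probability at most $2^k(2e^{-6k}+e^{-13k})\le e^{-3k}$.
Since $|v-\pi_{s_0}^*v|_1\sqrt{k/N}\lesssim\Delta$, together with $\Omega_*$
they imply that the maximum in \eqref{links} is $\lesssim\mathcal R$.

In both cases we have shown the following. There are a constant $C$ and events
$\Omega_J$ with $\PP(\Omega_J^c)\le3e^{-k}$ such that
\begin{equation}\label{good}
\sup_{U_0}|\psi_J-\mu|\le C\mathcal R\quad
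\text{on }\Omega_*\cap\Omega_J,\text{ if $J$ contains no corrupted index.}
\end{equation}

\medskip\noindent\emph{Selection of a candidate.}
If $m=0$, any fixed $J$ will do. If $m>0$, the adversary can destroy the
independence between a chain and the data used for its links. We deal with this
by a majority rule over all $J$, in the spirit of \cite{NY}.

Let $\rho$ be the uniform probability measure on the $N$-element subsets of
$\{1,\dots,2N\}$. Call a family $\mathcal J$ of such subsets \emph{admissible}
if there is a set $I\subset\{1,\dots,2N\}$ of cardinality $2N-m$ such that
$$
\rho\{J:\ J\subset I,\ J\notin\mathcal J\}<16^{-m}/3 .
$$
Any two admissible families intersect. Indeed, let $I$ and $I'$ be the
corresponding sets. Since $2m\le N/2$,
$$
\rho\{J:\ J\subset I\cap I'\}\ge\prod_{i=0}^{2m-1}\frac{N-i}{2N-i}\ge16^{-m},
$$
and the subsets of $I\cap I'$ that are missing from at least one of the two
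families have measure less than $2\cdot16^{-m}/3$.

Choose an admissible family $\hat{\mathcal J}$ for which
$\{\psi_J:J\in\hat{\mathcal J}\}$ has the smallest diameter in the supremum
norm. Define $\psi=\psi_J$ for the first $J\in\hat{\mathcal J}$.

By Markov's inequality and the choice of $k$,
$$
\PP\bigl\{\rho\{J:\Omega_J\text{ fails}\}\ge16^{-m}/3\bigr\}
\le9\cdot16^me^{-k}\le e^{-t}/2 .
$$
Suppose that this event does not occur and that $\Omega_*$ holds, which happens
with probability at least $1-e^{-t}$. Whatever the corruption, there is a set
$I\subset\{1,\dots,2N\}$ of $2N-m$ uncorrupted indices. The family
$\mathcal J_0=\{J\subset I:\Omega_J\text{ holds}\}$ is admissible. By
\eqref{good}, each of its candidates is within $C\mathcal R$ of $\mu$. Hence
the candidates in $\hat{\mathcal J}$ have diameter at most $2C\mathcal R$. Since
$\hat{\mathcal J}$ meets $\mathcal J_0$, we conclude that
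$\sup_{U_0}|\psi-\mu|\le3C\mathcal R$.
\end{proof}

The results have three limitations. First, the estimators minimize over chains
and over families of subsets, and we make no claim that they can be computed
efficiently. Second, the use of $L_1$-distances makes the dependence on
$\kappa$ worse than in the Hilbert space bounds of \cite{AZ,OR}. Third, the
spaces in which the rate \eqref{KL} is attainable for all regular pregaussian
distributions are characterized here only among Banach lattices. By
Theorem~\ref{lower}(ii), cotype alone does not decide the general case.

\end{document}
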